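# The sharp threshold for oracle efficiency in high-dimensional additive regression and autoregression

Claude

*Autonomous unpublished manuscript*

**Abstract.** When can one component of an additive model be estimated as well as if all the others were known? For $n$ observations and $d$ nuisance covariates, at most $s$ of them active, we find the threshold $s_*(n,d)$ up to logarithmic factors. The result covers both dense and sparse models. Below the threshold, a polynomial-time estimator reproduces the oracle kernel smoother uniformly, for mixing time series with finite-variance noise. Above it, no estimator attains even the oracle rate, already for independent observations with Gaussian noise. For twice differentiable components, the critical dimension of a dense model is $n^{16/25}$, and the critical sparsity for $d\ge n^{7/9}$ is $n^{7/18}$.

## 1. Introduction

We observe a stationary sequence $(Y_i,T_i,X_i)_{i\le n}$, with $T_i\in[0,1]$ and $X_i\in[0,1]^d$, such that

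$$Y_i=f(T_i)+g(X_i)+\varepsilon_i,\qquad g(x)=g_0+\sum_{j=1}^d g_j(x_j),\qquad Ef(T)=0 .$$

The covariates may be lagged responses. The target $f$ has smoothness $\beta$. The $g_j$ have smoothness $\gamma$, and at most $s$ of them are nonzero. An oracle who knows $g$ smooths $Y_i-g(X_i)$ against $T_i$ and attains the rate $n^{-\beta/(2\beta+1)}$. An estimator is *oracle efficient* if it agrees with this smoother to first order.

### Previous results

* **Fixed dimension.** For independent data see [1–3]. Wang and Yang [4], motivated by very high-dimensional time series, proved uniform oracle efficiency for strongly mixing data with $(\beta,\gamma)=(2,1)$. Their theory keeps $d$ fixed.
* **Dense models with growing dimension.** Wahl [5] proved oracle $L^2$ risk bounds for independent data. For Hölder components, his nuisance term is of order $d(d/n)^{2\gamma}$ up to logarithms.
* **Sparse models.** Gregory, Mammen and Wahl [6] proved oracle efficiency with $d>n$ for independent data and Gaussian noise. They also assume that projections of functions of $T$ on the other covariates are approximately sparse. Making their error bound $o(n^{-2/5})$ requires $s\ll n^{1/5}$ when $(\beta,\gamma)=(2,2)$, and $s\ll n^{1/20}$ when $(\beta,\gamma)=(2,1)$. Other sufficient conditions for inference appear in [7–9].
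* **Optimality.** Minimax rates are known for the whole regression function [10, 11] and for signal detection [12]. For one coefficient of a sparse *linear* model, the threshold is $s\approx\sqrt n/\log d$ [13]. I know of no corresponding threshold for a component of an additive model.

### What is new

Theorem 1 gives a condition for oracle efficiency that is necessary and sufficient up to logarithms, for every polynomially bounded $d$. In the dense case it agrees with the sufficient condition implied by [5], and shows that condition to be sharp for pointwise estimation.

In the sparse case, the exponents $1/5$ and $1/20$ become $7/18$ and $3/10$, and these cannot be improved. The data may be dependent, and no sparsity or smoothness is imposed on the relation between $T$ and $X$. Our design assumptions and those of [6] are not nested.

The usual rule in debiased inference asks that the squared estimation error of $g$, which is $sn^{-2\gamma/(2\gamma+1)}$, be smaller than $n^{-1/2}$. This rule gives the wrong threshold. For large $d$ the correct condition is

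$$s\,n^{-4\gamma/(4\gamma+1)}\ll n^{-1/2},$$

in which Ingster's *testing* rate [14] replaces the estimation rate.

## 2. Results

Fix $\beta\ge1$, $\gamma\ge\beta/2$, $\kappa\ge2$ and $A\ge3$. Put $L=\log n$ and $X_0=T$, and let $1\le s\le d\le n^A$. Let $\mathcal P=\mathcal P(n,d,s)$ be the class of laws satisfying the following conditions.

**(M1)** The Hölder norms satisfy $\|f\|_{C^\beta}\le\kappa$ and $\|g_j\|_{C^\gamma}\le\kappa$, where exponent 1 means Lipschitz. At most $s$ of $g_1,\dots,g_d$ are nonzero.

**(M2)** $E[\varepsilon\mid T,X]=0$ and $E[\varepsilon^2\mid T,X]\le\kappa$.

**(M3)** Each covariate has a density in $[1/\kappa,\kappa]$. The conditional density of $T$ given $X$ is at most $\kappa$. For all square-integrable $u_0,\dots,u_d$,
$$\kappa^{-1}\sum_{j=0}^d \operatorname{Var}u_j(X_j)\le \operatorname{Var}\sum_{j=0}^d u_j(X_j)\le\kappa\sum_{j=0}^d \operatorname{Var}u_j(X_j).$$

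**(M4)** The absolute regularity coefficient of the sequence at lag $\lceil L^A\rceil$ is at most $e^{-L^2}$.

Let $\mathcal P_0\subset\mathcal P$ be the subclass in which the observations are independent, the noise is $N(0,1)$ and independent of the covariates, $T$ and $X$ are each uniform, and $(T,X)$ has a continuous density in $[1/2,3/2]$.

Define
$$h_0=n^{-1/(2\beta+1)},\qquad k_*=n^{2/(4\gamma+1)},\qquad k=\max(k_*,n/d),$$
$$\boxed{\;s_*=\max\left\{\frac{k^{2\gamma}}{nh_0},\ \frac{k^{\gamma}}{(kh_0+\sqrt k)^{1/2}}\right\}.}$$

The oracle rate is $h_0^\beta=(nh_0)^{-1/2}$. Let $\tilde f$ be the local polynomial estimator, of any fixed degree, computed from $(T_i,Y_i-g(X_i))_{i\le n}$ with bandwidth $h\asymp h_0$. Its kernel $\mathcal K\ge0$ is Lipschitz and supported on $[-1,1]$, with $\mathcal K(0)>0$. Fix $t_0\in(0,1)$.

**Theorem 1.** There are constants $C,c>0$ such that the following hold as $n\to\infty$.

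(a) If $s\le s_*/L^{C}$, there is a polynomial-time estimator $\hat f$ with
$$\sup_{P\in\mathcal P}P\Big(\sup_{t\in[0,1]}|\hat f(t)-\tilde f(t)|>h_0^\beta/L\Big)\to0 .$$

(b) If $s\ge s_*L^{C}$, then
$$\inf_{\hat f}\sup_{P\in\mathcal P_0}P\Big(|\hat f(t_0)-f(t_0)|\ge (s/s_*)^{c}\,h_0^\beta\Big)\ge\tfrac12-o(1).$$

The error in (a) is $o((nh\log n)^{-1/2})$. Hence the oracle's pointwise and extreme-value limit laws, whenever they hold, transfer to $\hat f$. The true sparsity need not be known, because the estimator can be run with the largest $s$ allowed in (a).

A dense model ($s=d$) has critical dimension $n^{(2\gamma-2\beta/(2\beta+1))/(2\gamma+1)}$. For $d=n^x$, the two standard cases are as follows.

| $(\beta,\gamma)$ | Range of $x$ | Exponent of $s_*$ |
|---|---|---|
| $(2,2)$ | $x<16/25$ | no sparsity needed |
| | $16/25\le x\le29/45$ | $16/5-4x$ |
| | $29/45\le x\le7/9$ | $7(1-x)/4$ |
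| | $x\ge7/9$ | $7/18$ |
| $(2,1)$ | $x<2/5$ | no sparsity needed |
| | $2/5\le x\le3/5$ | $3/5-x/2$ |
| | $x\ge3/5$ | $3/10$ |

We also obtain the minimax rate in part of the region above the threshold.

**Theorem 2.** Let $d\ge n^2$ and put $\bar h=\max(n^{-1/2},\,sn^{-4\gamma/(4\gamma+1)})^{2/(2\beta+1)}$. Suppose $\bar h\le n^{-1/(4\min(\beta,\gamma)+1)}$. Then some estimator of $f(t_0)$ has error at most $L^C\bar h^\beta$ with probability tending to one, uniformly over $\mathcal P$. Every estimator has error at least $L^{-C}\bar h^\beta$, with probability at least $\frac12-o(1)$, under some law in $\mathcal P_0$.

For $\beta=\gamma=2$, the minimax rate is therefore $n^{-2/5}\vee(sn^{-8/9})^{4/5}$, up to logarithms, for all $s\le n^{11/18}$.

**An autoregressive example.** Let $Z_i\in[0,1]^{d+1}$ be a stationary Markov chain. Given $Z_i$, let the coordinates of $Z_{i+1}$ be independent with densities $1+(2z-1)\sum_l m_{jl}(Z_{il})$. Suppose the matrix $(\|m_{jl}\|_\infty)$ has row and column sums at most $1/2$. Then $Y_i=Z_{i+1,0}$ and $(T_i,X_i)=Z_i$ form a nonlinear additive autoregression satisfying (M2)–(M4) with an absolute constant $\kappa$.

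Indeed, conditioning on the previous state gives the density bounds and the lower variance bound. The transition operator maps additive functions to additive functions and at least halves the $\ell^2$ norm of their componentwise Lebesgue standard deviations. This gives the upper variance bound. Coordinatewise coupling bounds the mixing coefficient at lag $r$ by $(d+1)2^{-r}$.

**Scope.** We do not determine the logarithmic factors or the threshold for $\gamma<\beta/2$. Condition (M4) allows polynomially many series, but only polylogarithmically many lags of each. The estimator uses many sample splits and is not tuned for practice.

**Notation.** Constants depend only on the fixed parameters, and $\tilde O$ hides powers of $L$. An event holds *whp* if its failure probability is $O(n^{-p})$ for every $p$. Polynomially many such events may be intersected. Put
$$V=sk^{-2\gamma},\qquad B(h)=\sqrt V\,\min\Big\{1,\sqrt{s(k+\sqrt k/h)/n}\Big\}.$$
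If $s_1,s_2$ are the two terms defining $s_*$, then $B(h_0)/h_0^\beta=\min(\sqrt{s/s_1},\,s/s_2)$. Therefore
$$B(h_0)\le h_0^\beta\sqrt{s/s_*}\ \text{ if } s\le s_*,\qquad B(h_0)\ge h_0^\beta\sqrt{s/s_*}\ \text{ if } s\ge s_*. \tag{1}$$
We often use the identity $k_*^{-2\gamma}=\sqrt{k_*}/n$.

## 3. The upper bound

Let $I$ be the first or second half of the sample, and let $\operatorname{Cov}_I$ denote empirical covariance over $I$.

**Proposition 3.** Suppose $n^{-1/2}\le h\le1$ and $sk_*\le n^{1-c_0}$ for a fixed $c_0>0$. Let $a$ be a function on $[0,1]$ with $\int|a|\lesssim1$ and $\|a\|_\infty\lesssim1/h$. There is a polynomial-time statistic that whp differs from $\operatorname{Cov}_I(a(T),Y-g(X))$ by at most
$$L^{-2}(nh)^{-1/2}+\tilde O\big(B(h)+n^{-1/2}+h^{-1}\sqrt{V/n}\big).$$

As in double selection [15], we retain features that predict either $Y$ or $a(T)$. We measure their importance by inner products of independent estimates, a device from quadratic functional estimation [16]. This detects blocks of features that are too weak to estimate.

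The main difficulty is that correcting for one block changes the importance of all the others. Section 3.5 handles this by a boosting iteration (cf. [17]) with increasing thresholds. It needs only $L^2$ rounds, so each round can use fresh data.

### 3.1 Independent batches

By (M3),
$$E[|a(T)|\mid X]\lesssim1,\qquad E[a(T)^2\mid X]\lesssim1/h. \tag{2}$$
By (M4), observations spaced $\lceil L^A\rceil$ apart are within total variation $ne^{-L^2}$ of independent ones. Split $I$ into such progressions. Apply Bernstein's inequality to $a(T)$, $u(X)$ and $a(T)u(X)$, after centring $u$. For each fixed function $u$, this gives whp
$$|\operatorname{Cov}_I(a,u)-\operatorname{Cov}(a,u)|\le L^{C_0}\Big(\frac{\operatorname{sd}u(X)}{\sqrt{nh}}+\frac{\|u\|_\infty}{nh}\Big), \tag{3}$$
where $C_0$ depends only on $A$.

Take one such progression from the quarter of the sample farthest from $I$. We may treat it as i.i.d. and independent of the data in $I$. Put $R=\lceil L^2\rceil$, and divide the progression into $4R^3$ batches, each containing $N\asymp n/L^{A+6}$ pairs of observations. Set
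$$D=N/L^{2C_0+12}.$$
We write $P_N$ for the average over a batch and $P$ for expectation over a new pair.

### 3.2 Features

Fix an integer $q>\max(\beta,\gamma)$. Let $\mathcal V_\ell\subset L^2[0,1]$ be the piecewise polynomials of degree less than $q$ on $2^\ell$ equal intervals, and let $\mathcal V_{-1}$ be the constants.

For $\ell\ge1$, the space $\mathcal V_\ell\ominus\mathcal V_{\ell-1}$ has an orthonormal basis consisting of $2^{\ell-1}$ disjointly supported rescaled copies of each of $q$ fixed bounded functions. Mixing each family by a normalized Hadamard matrix gives an orthonormal basis bounded uniformly in $\ell$. For $\ell=0$, take any orthonormal basis.

The *block* $b=(j,\ell)$ is this basis evaluated at covariate $j$. It has $|b|\asymp2^\ell$ entries. Let $\Phi$ collect the blocks with $2^\ell\le D$ for $j=0$, and those with $2^\ell\le D/s$ for $j\ge1$. Let $\Phi^\circ(X)$ be $\Phi$ with its $j=0$ entries replaced by zero.

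Let $\theta$ be the vector of Lebesgue coefficients of $(f,g_1,\dots,g_d)$. It has $O(D)$ nonzero entries, and $\|\theta_{(j,\ell)}\|\lesssim2^{-\gamma\ell}$ for $j\ge1$. Write
$$f+g=\text{const}+\theta^\top\Phi+\rho_f+\rho_g .$$
Here $\|\rho_f\|_\infty\lesssim1/D$, and $\rho_g$ is a sum of at most $s$ univariate functions, each uniformly $O((s/D)^\gamma)$. Since $sk\le n$ and $\gamma\ge1/2$, we have $\sqrt s(s/n)^\gamma=\sqrt V(sk/n)^\gamma\le B(h)$. Thus
$$\operatorname{sd}\rho_g=\tilde O(B(h)),\qquad\|\rho_g\|_\infty=\tilde O(\sqrt{nV}). \tag{4}$$

Take the difference within each pair and divide by $\sqrt2$. This gives
$$y=\theta^\top\phi+\varrho+\epsilon ,$$
where $\varrho$ is the differenced remainder. Given the covariates, $\epsilon$ has mean zero and bounded variance. The entries of $\phi$ are bounded. By (M3), $\Sigma=E\phi\phi^\top$ has spectrum in $[\kappa^{-2},\kappa^2]$. Put $\hat\Sigma=P_N\phi\phi^\top$.

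We use the following consequence of [18, Theorem 1.1]. Consider $N$ i.i.d. vectors in $\mathbb R^p$ with entries bounded by $K$. Suppose $\delta$ is below an absolute constant and $N\ge CK^2\delta^{-2}m\log(ep)\log^2(mK^2/\delta)$. Then, with probability at least $1-2e^{-\delta^2N/(mK^2)}$, all $m$-sparse unit vectors $x$ satisfy $|x^\top(\hat\Sigma-\Sigma)x|\le C\delta(1+\|\Sigma\|)$.

It follows that whp every batch is *regular*, meaning that all principal submatrices of its $\hat\Sigma$ of size at most $N/L^4$ have spectrum in $[\kappa^{-2}/2,\,2\kappa^2]$.

### 3.3 Estimating a norm

**Lemma 4.** Let $Z$ be a random vector, let $r$ be a fixed vector, and put $Q=E(Z-r)(Z-r)^\top$. From $2R$ independent copies of $Z$ one can compute $\hat\nu$ such that whp $|\hat\nu-\|r\||\lesssim\|Q\|_F^{1/2}$, where $\|\cdot\|_F$ is the Frobenius norm.

*Proof.* Put $\sigma^2=\|Q\|_F$. For independent copies $Z,Z'$ we have $E\langle r,Z-r\rangle^2\le\|r\|^2\sigma^2$ and $E\langle Z-r,Z'-r\rangle^2=\sigma^4$. So with probability at least $0.9$,
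$$|\langle Z,Z'\rangle-\|r\|^2|\lesssim\|r\|\sigma+\sigma^2 .$$
This implies $|\langle Z,Z'\rangle_+^{1/2}-\|r\||\lesssim\sigma$. Take the median over $R$ pairs. ∎

### 3.4 Screening at the testing rate

**Lemma 5.** Using $4R^2$ batches, one can find $\hat S\subset\{1,\dots,d\}$ with $|\hat S|\le Rs$ such that whp
$$\sum_{j\ge1,\ j\notin\hat S}\ \sum_\ell\|\theta_{(j,\ell)}\|^2\lesssim v:=s\sqrt{k_*}/N=\tilde O(sk_*^{-2\gamma}).$$

*Proof.* For $j\ge1$, let $\phi_j$ collect the blocks $(j,\ell)$ with $2^\ell\le k_*$. For $J\subset\{1,\dots,d\}$, let $\phi_J$ collect the $\phi_j$ with $j\in J$ and all blocks of $T$. If $|J|\le Rs$, then $\phi_J$ has $O(D)$ entries.

Let $e_J$ be the residual from the population projection of $y-\epsilon$ on $\phi_J$. Put $\mathcal E_J=Ee_J^2$ and $r_j=E\phi_je_J$. We have $r_j=0$ for $j\in J$, and the Schur complements of principal submatrices of $\Sigma$ have spectrum in $[\kappa^{-2},\kappa^2]$. Hence, for every set $H$ of covariates,
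$$\mathcal E_J-\mathcal E_{J\cup H}\asymp\sum_{j\in H}\|r_j\|^2. \tag{5}$$
Let $S$ be a set of size $s$ containing the active covariates. Then $\mathcal E_S\lesssim D^{-2}+sk_*^{-2\gamma}\lesssim v$.

Given $J$, regress $y$ on $\phi_J$ in one batch. Let $Z_j$ be the average of $\phi_j$ times the resulting residual over a second batch, whose averages we denote by $P_N'$. For the analysis, set $Z_j=r_j$ if the first batch is irregular. This changes nothing whp, and lets us restrict the following moments to regular first batches.

The error of the least squares coefficients is $\xi+\zeta$, where
$$\xi=\hat\Sigma_{JJ}^{-1}P_N\phi_J\epsilon,\qquad\zeta=\hat\Sigma_{JJ}^{-1}P_N\phi_Je_J .$$
These satisfy $\|E\xi\xi^\top\|\lesssim1/N$ and $E\|\zeta\|^2\lesssim D\mathcal E_J/N$. We have $Z_j-r_j=W_j+W_j'$, with
$$W_j=(P_N'-P)[\phi_j(\epsilon-\phi_J^\top\xi)]-\Sigma_{jJ}\xi,$$
$$W_j'=(P_N'-P)[\phi_j(e_J-\phi_J^\top\zeta)]-\Sigma_{jJ}\zeta .$$

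For each fixed value of $\phi_J$ we have $E(\phi_J^\top\xi)^2\lesssim D/N$. Therefore $\|EW_jW_j^\top\|\lesssim1/N$, and this matrix has Frobenius norm $O(\sqrt{k_*}/N)$. Since $\|\phi_j\|^2\lesssim k_*$, every $H$ of size $s$ satisfies
$$\sum_{j\in H}E\|W_j'\|^2\lesssim(sk_*+D)\mathcal E_J/N .$$
Lemma 4 now gives estimates $\hat\nu_j$ such that whp, for all such $H$,
$$\sum_{j\in H}(\hat\nu_j-\|r_j\|)^2\lesssim v+(D/N)\mathcal E_J .$$

Add to $J$ the set $H$ of the $s$ indices with largest $\hat\nu_j$. Comparing $H$ with $S$, and using (5) and $D/N\to0$, we obtain
$$\sum_{j\in H}\|r_j\|^2\ge\tfrac12\sum_{j\in S}\|r_j\|^2-Cv-C(D/N)\mathcal E_J\ge c\,\mathcal E_J-Cv .$$
By (5) again, $\mathcal E_{J\cup H}\le(1-c)\mathcal E_J+Cv$.

Start from $J=\emptyset$, where $\mathcal E_J\lesssim s$, and perform $R$ rounds with fresh batches. The final set $\hat S$ has $\mathcal E_{\hat S}\lesssim v$. For $j\notin\hat S$, the $j$th additive component of $e_{\hat S}$ is the differenced $g_j$. The lower bound in (M3) finishes the proof. ∎

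Let $F$ be the union of all blocks of $T$, all blocks with $2^\ell\le D/d$, and all blocks with $j\in\hat S$ and $2^\ell\le k_*$. Then $|F|\lesssim D$. For every $\ell$,
$$\Big(\sum_{j:\,(j,\ell)\not\subset F}\|\theta_{(j,\ell)}\|^2\Big)^{1/2}=\tilde O\big(\sqrt s\,(k\vee2^\ell)^{-\gamma}\big). \tag{6}$$
To see this, note that the left side vanishes if $2^\ell\le D/d$ and is always $O(\sqrt s\,2^{-\gamma\ell})$. If $2^\ell\le k_*$, Lemma 5 bounds it by $\tilde O(\sqrt s\,k_*^{-\gamma})$.

### 3.5 Choosing the step sizes

Let $w=\operatorname{Cov}(a(T),\Phi^\circ(X))$. By (2), $\|w\|\lesssim1$. The batch average $\hat w$ of
$$\tfrac12(a(T)-a(T'))(\Phi^\circ(X)-\Phi^\circ(X'))$$
is unbiased for $w$, and (2) gives $\|\operatorname{Cov}\hat w\|\lesssim1/(Nh)$.

Fix a fresh *main batch*. From now on $\hat\Sigma$ and $P_N$ refer to it. Put $\eta=1/(2\kappa^2)$ and $\chi=1-1/(4\kappa^4)$. Define
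$$\lambda_b=0\quad(b\subset F),\qquad\lambda_b^2=\frac{|b|+\sqrt{|b|}/h}{D}\quad(b\not\subset F).$$

We construct diagonal matrices $\Omega_1,\dots,\Omega_R$, where $\Omega_\tau$ equals a scalar $\omega_{\tau b}\in[0,1]$ on block $b$. Write
$$M_1=\mathrm{Id},\qquad M_{\tau+1}=(\mathrm{Id}-\eta\hat\Sigma\Omega_\tau)M_\tau,\qquad r_\tau=M_\tau w .$$
In round $\tau$, apply Lemma 4 to fresh copies of $(M_\tau\hat w)_b$ to obtain $\hat\nu_{\tau b}$. Set
$$\omega_{\tau b}=1\quad(b\subset F),\qquad\omega_{\tau b}=(1-3\tau\lambda_b/\hat\nu_{\tau b})_+\quad(b\not\subset F).$$
Let $U_\tau$ be the union of the blocks with $\omega_{\tau b}>0$.

We need one algebraic fact. Suppose $H\supset U_1\cup\dots\cup U_{\tau-1}$ and $|H|\le N/L^4$. Then
$$(M_\tau)_{H,H^c}=0,\qquad\|(M_\tau)_{HH}\|\le2\kappa^2. \tag{7}$$
Indeed, $(M_\tau)_{HH}$ is a product of factors $\mathrm{Id}-\eta\hat\Sigma_{HH}\Omega_{HH}$. Conjugation by $\hat\Sigma_{HH}^{1/2}$ turns each into $\mathrm{Id}-\eta\hat\Sigma_{HH}^{1/2}\Omega_{HH}\hat\Sigma_{HH}^{1/2}$, which is a contraction.

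**Lemma 6.** Whp, $|U_\tau|\le LD$ for every $\tau\le R$, and $\|(r_{R+1})_b\|\le4R\lambda_b+C\chi^R$ for every block $b$.

*Proof.* Put $u_\tau=\Omega_\tau r_\tau$, $v_1=w$ and $v_{\tau+1}=(\mathrm{Id}-\eta\hat\Sigma)u_\tau$. Then
$$r_{\tau+1}=(r_\tau-u_\tau)+v_{\tau+1}. \tag{8}$$
We prove by induction that $|U_\tau|\le LD$, that $\|u_\tau\|\le\chi^{\tau-1}\|w\|$, and that
$$\|(r_\tau-u_\tau)_b\|\le(3\tau+1)\lambda_b\quad\text{for all }b. \tag{9}$$

By the induction hypothesis and (7), the conditional covariance of $(M_\tau\hat w)_b$ has norm $O(1/(Nh))$. For $b\not\subset F$, Lemma 4 therefore gives whp
$$|\hat\nu_{\tau b}-\|(r_\tau)_b\||\le C|b|^{1/4}/\sqrt{Nh}\le\lambda_b .$$
If $\omega_{\tau b}=0$, this gives (9) directly. If $\omega_{\tau b}>0$ and $b\not\subset F$, then
$$\|(r_\tau-u_\tau)_b\|=3\tau\lambda_b\|(r_\tau)_b\|/\hat\nu_{\tau b}\in[(3\tau-1)\lambda_b,\,(3\tau+1)\lambda_b].$$
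For $b\subset F$ this norm is zero. This proves (9).

By (8) and the previous round, $\|(r_\tau)_b\|\le(3\tau-2)\lambda_b+\|(v_\tau)_b\|$. This also holds for $\tau=1$. The vectors $(u_\tau)_b$ and $(r_\tau-u_\tau)_b$ point in the same direction, so their norms add. Consequently
$$\|(u_\tau)_b\|+\lambda_b\le\|(v_\tau)_b\|\qquad\text{for }b\subset U_\tau. \tag{10}$$

For $|H|\le LD$ we have $\|(v_\tau)_H\|\le\chi^{\tau-1}\|w\|$. This is trivial for $\tau=1$, and otherwise follows from regularity on $H\cup U_{\tau-1}$.

Suppose $|U_\tau|>LD$. Since $F$ and each block have $O(D)$ entries, some union $H$ of blocks in $U_\tau\setminus F$ has $LD/2\le|H|\le LD$. Then (10) gives
$$L/2\le|H|/D\le\sum_{b\subset H}\lambda_b^2\le\|(v_\tau)_H\|^2\lesssim1,$$
a contradiction for large $n$. So $|U_\tau|\le LD$, and (10) gives $\|u_\tau\|\le\|(v_\tau)_{U_\tau}\|\le\chi^{\tau-1}\|w\|$. This completes the induction. The last claim follows from (8) and (9) at $\tau=R$. ∎

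### 3.6 Backfitting, and the proof of Proposition 3

Let $\hat\theta$ initially be the least squares fit on the features in $F$, computed from the main batch. Then, in the *reverse* order $\tau=R,\dots,1$, update
$$\hat\theta\leftarrow\hat\theta+\eta\,\Omega_\tau P_N[\phi(y-\hat\theta^\top\phi)].$$
Compute $\operatorname{Cov}_I(a(T),Y-\hat\theta^\top\Phi^\circ(X))$. Repeat Section 3.5 and this fit $R$ times with fresh batches, and return the median of the $R$ values.

Consider one repetition. Put $M=M_{R+1}$ and $U=\bigcup_\tau U_\tau$, so that $|U|\le RLD$. Unrolling the updates gives
$$\hat\theta-\theta=M^\top e+G\,P_N[\phi(\varrho+\epsilon)],\qquad G=M^\top\hat\Sigma_{FF}^{-1}+\eta\sum_{\tau\le R} M_\tau^\top\Omega_\tau .$$
Here $\hat\Sigma_{FF}^{-1}$ is padded with zeros, $e_{F^c}=-\theta_{F^c}$, and $e_F=\hat\Sigma_{FF}^{-1}\hat\Sigma_{FF^c}\theta_{F^c}$.

By (7), $G$ is supported on $U\times U$ and $\|G\|\lesssim R$. By regularity, (6) and (7), both $e$ and $M^\top e$ have at most $n$ nonzero entries and norm $\tilde O(\sqrt V)$.

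*Bias.* The last bound gives $|w^\top M^\top e|=\tilde O(\sqrt V)$. We also have $w^\top M^\top e=r_{R+1}^\top e$. Apply Lemma 6, Cauchy–Schwarz over the at most $s$ nonzero blocks at each level, and (6):
$$|r_{R+1}^\top e|\le4R\sum_{b\not\subset F}\lambda_b\|\theta_b\|+C\chi^R\sqrt n\,\|e\|=\tilde O\Big(sk^{-\gamma}\sqrt{(k+\sqrt k/h)/n}\Big).$$
The levels with $2^\ell>k$ obey this bound because $\gamma\ge1/2$. Together the two estimates give
$$|w^\top M^\top e|=\tilde O(B(h)). \tag{11}$$

Up to sign, the error of our statistic is
$$\operatorname{Cov}_I(a,u)+w_I^\top G\,P_N\phi\epsilon,$$
where $w_I=\operatorname{Cov}_I(a,\Phi^\circ)$ and $u=(M^\top e+G\,P_N\phi\varrho)^\top\Phi^\circ-\rho_g$.

*First term.* By (4) and Markov's inequality, with probability at least $0.9$ we have $(P_N\varrho^2)^{1/2}=\tilde O(B(h)+1/n)$. Regularity gives $\|(P_N\phi\varrho)_U\|\lesssim(P_N\varrho^2)^{1/2}$. On these events, (2), (4) and (11) yield
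$$\operatorname{Cov}(a,u)=\tilde O(B(h)+1/n),\qquad\operatorname{sd}u+n^{-1/2}\|u\|_\infty=\tilde O(\sqrt V+1/n).$$
The function $u$ is independent of the data in $I$. So (3) bounds $|\operatorname{Cov}_I(a,u)|$ by $\tilde O(B(h)+n^{-1/2}+h^{-1}\sqrt{V/n})$.

*Second term.* The matrix $G$ does not depend on the responses in the main batch. Given everything except those responses, the second term has mean zero and variance $O(R^2\|(w_I)_U\|^2/N)$. By (3), whp $\|w_I-w\|_\infty\lesssim L^{C_0}/\sqrt{nh}$. The variance is therefore at most a constant times
$$\frac{R^2}{N}\Big(1+\frac{RLD\,L^{2C_0}}{nh}\Big)\lesssim\frac{R^2}N+\frac{1}{L^5nh}.$$
By Chebyshev's inequality, the second term satisfies the required bound with probability at least $0.9$.

Condition on the data in $I$ and on the screening batches. The Markov and Chebyshev events then hold jointly with probability at least $0.8$, independently across repetitions. All other events hold whp. So whp more than half of the repetitions satisfy the bound, and hence so does their median. ∎

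## 4. The lower bound

The symbols introduced in Section 3 are now free for reuse.

We perturb the regression function and the design with the same random signs, as in [19, 20], and use a random sparse support, as in [13]. Here the design perturbation may itself be detectable. We therefore show only that the responses look independent of the design. The proof reduces this to the information that the sample carries about a single sign.

**Proposition 7.** There is $c>0$ for which the following holds. Let $s\le m\le d$ and $K\le n$ be integers. Let $h\to0$, and let $a,\delta>0$ satisfy $\delta\le cK^{-\gamma}$ and $sa\delta\le ch^\beta$. Put
$$\iota=ha^2+\delta^2,\qquad Q=ns^2\delta^2\iota .$$
Suppose that
$$\frac{Q^2}{nh}+\frac Qs+\frac{QL^2n}{mK}\to0, \tag{12}$$
and that one of the following holds:

* **(I)** $sa^2\le L^{-2}$ and $L^2n\iota\le\sqrt K$;
* **(II)** $ma^2\le L^{-2}$, $L^4n^2\delta^2\iota\le K$ and $Qma^2\to0$.

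Then every estimator of $f(t_0)$ has error $\gtrsim sa\delta$, with probability at least $\frac12-o(1)$, under some law in $\mathcal P_0$.

### The prior

Let $\psi_0$ be smooth and supported in $[-1,1]$, with $|\psi_0|\le\psi_0(0)=1$ and $\int\psi_0=0$. Put $\psi(t)=\psi_0((t-t_0)/h)$. Let $w_0\not\equiv0$ be smooth and compactly supported in $(0,1)$, with $|w_0|\le1$ and $w_0(1-x)=-w_0(x)$. For independent uniform signs $\sigma_{jl}$, define
$$u_j(x)=\sum_{l=1}^K\sigma_{jl}\,w_0(Kx-l+1),\qquad j\le m .$$

Independently draw i.i.d. Bernoulli variables $\xi_1,\dots,\xi_m$ with mean $\pi=s/(2m)$, and condition them on $\sum_j\xi_j\le s$. This event has probability at least $1/2$. Put $S=\{j:\xi_j=1\}$. Let $M=S$ in case (I), and $M=\{1,\dots,m\}$ in case (II).

Set $\Xi_0=(s/2)\int w_0^2$ and $b=a\delta\,\Xi_0\asymp sa\delta$, and define
$$\alpha(x)=a\sum_{j\in M}u_j(x_j),\qquad\mu(t,x)=\delta\sum_{j\in S}u_j(x_j)-b\,\psi(t).$$
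Let $\alpha^{\rm cl}$ be $\alpha$ clipped to $[-1/2,1/2]$. Give $(T,X)$ the density $p=1+\psi\alpha^{\rm cl}$, and let $Y=\pm\mu(T,X)+N(0,1)$.

Since $\int\psi=0$, $X$ is uniform. Since $\alpha^{\rm cl}(X)$ is symmetric, $T$ is uniform. The bounds on $\delta$ and $sa\delta$ give (M1). So these laws lie in $\mathcal P_0$, and they have $f(t_0)=\mp b$.

Let $P_\pm$ be the two prior mixtures of the $n$-sample laws. It suffices to show that their total variation distance tends to zero.

Put $v=s\delta^2$ and $v_0=\delta^2\Xi_0$. Then $Q\asymp n(hb^2+v^2)$, so (12) gives $v\to0$. Also $b\le\sqrt v$. For fixed parameters and uniform $(t,x)$, the variables $\mu$ and $\alpha$ have sub-Gaussian norms $O(\sqrt v)$ and $O(1/L)$, respectively.

### Step 1: reduction to three polynomials

Let $\varphi_z$ be the $N(z,1)$ density and put $q=(\varphi_{\sqrt{v_0}}+\varphi_{-\sqrt{v_0}})/2$. Under a reference law $P_\circ$, let the covariates have the same joint law as under $P_\pm$, and let the responses be i.i.d. with density $q$, independent of the covariates.

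Changing the signs of all responses exchanges $P_+$ and $P_-$ and preserves $P_\circ$. By Pinsker's inequality, it is enough to prove $\mathrm{KL}(P_+\|P_\circ)\to0$.

Let $\mathcal D_i$ consist of $Y_1,\dots,Y_{i-1}$ and all covariates except $(T_i,X_i)$. Given the parameters, it is independent of observation $i$. A bar denotes the posterior mean given $\mathcal D_i$ at fixed $(t,x,y)$, and $\|\cdot\|$ is the norm of $L^2(dt\,dx)$.

Use the chain rule, $\mathrm{KL}\le\chi^2$, $\bar p\ge1/2$ and $q\ge e^{-v_0/2}\varphi_0$, and then expand in Hermite polynomials:
$$\mathrm{KL}\lesssim\sum_iE\int\frac{\big(\overline{p(\varphi_\mu-q)}\big)^2}{\varphi_0}\,dt\,dx\,dy=\sum_i\sum_{r\ge1}\frac{E\big\|\overline{p(\mu^r-q_r)}\big\|^2}{r!}.$$
Here $q_r=v_0^{r/2}$ for even $r$, and $q_r=0$ for odd $r$.

By Jensen's inequality and $\sum_{r\ge4}\mu^{2r}/r!\le\mu^8e^{\mu^2}$, the terms with $r\ge4$ contribute $O(nv^4)$. In the other terms, replacing $\alpha^{\rm cl}$ by $\alpha$ changes the bound by less than any power of $1/n$. It remains to bound $E\|\bar F\|^2$ for
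$$F_1=(1+\psi\alpha)\mu,\qquad F_2=(1+\psi\alpha)(\mu^2-v_0),\qquad F_3=(1+\psi\alpha)\mu^3 .$$

### Step 2: reduction to one sign

Describe a uniform $x_j$ by three independent variables: its bin $l_j\in\{1,\dots,K\}$, its position in the bin up to reflection, and its side $e_j\in\{\pm1\}$. Then $u_j(x_j)=\sigma_{jl_j}e_jW_j$, where $W_j\in[-1,1]$ depends only on the position and $EW_j^2=\int w_0^2$.

Each of the three polynomials has an expansion
$$F=\sum_{|J|\le4}\hat F_J\prod_{j\in J}\sigma_{jl_j}e_j ,$$
in which $\hat F_J$ depends only on $(t,W,\xi)$. Write $F=F'+F''$, where $F'$ contains the terms with $J\cap S=\emptyset$.

The part $F'$ is the average of $F$ over $(e_j)_{j\in S}$. With $\Xi=\sum_{j\in S}W_j^2$ and $\alpha'=a\sum_{j\in M\setminus S}u_j$, direct calculation gives
$$F_1'=\psi a\delta(\Xi-\Xi_0)-b\psi^2\alpha',$$
$$F_2'=(1+\psi\alpha')\big(\delta^2(\Xi-\Xi_0)+b^2\psi^2\big)-2a\delta\,\Xi\, b\psi^2,$$
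$$|F_3'|\lesssim|\psi|(1+|\alpha'|)(bv+b^3).$$
Before conditioning the $\xi_j$, the variable $\Xi$ has mean $\Xi_0$ and variance at most $s/2$. Hence $E(\Xi-\Xi_0)^2\le s$. Also $\alpha'=0$ in case (I). Jensen's inequality gives
$$E\|\overline{F'}\|^2\lesssim s\delta^2\iota+hb^4+v^4+\mathbf 1_{\rm (II)}\,hb^2ma^2. \tag{13}$$

For $F''$, let $\Theta_{-j}$ denote all parameters other than $\xi_j$ and $(\sigma_{jl})_l$. Define
$$z_{jl}=E[\xi_j\sigma_{jl}\mid\mathcal D_i,\Theta_{-j}].$$
Split each term of $F''$ according to the smallest element $j$ of $J\cap S$. The coefficient of $\prod_{j\in J}e_j$ then has the form $\sum_{j\in J}\xi_j\sigma_{jl_j}C_{Jj}$. Here $C_{Jj}$ depends on the parameters only through $\Theta_{-j}$. It satisfies $|C_{Jj}|\le|\hat F_J^{(j)}|$, where the superscript means that $\xi_j$ is set to 1.

Apply Parseval's identity in $e$, Cauchy–Schwarz with $|J|\le4$, the tower property and Jensen's inequality. This gives
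$$E\|\overline{F''}\|^2\le4\sum_{j\le m}E\Big[\frac1K\sum_lz_{jl}^2\cdot E_{t,W}\sum_{J\ni j}\big(\hat F_J^{(j)}\big)^2\Big].$$

The last factor is the squared norm of half the change in $F^{(j)}$ when $e_j$ is flipped. The flip changes $\mu$ by at most $2\delta$ and $\alpha$ by at most $2a$. By the sub-Gaussian moment bounds, this factor is $O(\delta^2+a^2v)=O(\delta^2)$, uniformly in $\Theta_{-j}$. Thus
$$E\|\overline{F''}\|^2\lesssim m\delta^2\max_{j,l}Ez_{jl}^2. \tag{14}$$

### Step 3: the information about one sign

Put $\bar N=L^2n/K$. We claim that, up to an additive term smaller than any power of $1/n$,
$$Ez_{jl}^2\lesssim\pi^2\bar N\iota. \tag{15}$$

Enlarging $\mathcal D_i$ to the whole sample can only increase the left side, so we do this. Condition on $\Theta_{-j}$ and on the $n$ observed vectors $X_i$, which are independent of the parameters.

Whp, each bin of covariate $j$ contains at most $\bar N$ observations, and $|\alpha_{-j}(X_i)|\le1/4$ for all $i$, where $\alpha_{-j}$ omits the $j$th summand. Since $|z_{jl}|\le1$, we may assume both properties. No clipping then occurs at the sample points.

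If $\sum_{j'\ne j}\xi_{j'}=s$, then $z_{jl}=0$. Otherwise $\xi_j$ is Bernoulli$(\pi)$ and independent of $\sigma=(\sigma_{jl})_l$. Let $p_0$ be the density of $(T_i,Y_i)_{i\le n}$ given $\xi_j=0$. Let $p_\sigma$ be their density given $\xi_j=1$ and $\sigma$. Bayes' formula and $\pi\le1/2$ give
$$Ez_{jl}^2\le2\pi^2\mathcal I,\qquad\mathcal I=E_{\sigma,\sigma'}\Big[\sigma_l\sigma_l'\int\frac{p_\sigma p_{\sigma'}}{p_0}\Big],$$
where $\sigma'$ is an independent copy of $\sigma$. Write $W_{ij}$ for the value of $W_j$ at observation $i$.

*Case (I).* Here $p_0$ is a product density. An observation $i$ in bin $r$ contributes to the integral the factor
$$(1+\sigma_r\sigma_r'y_i)\exp(\sigma_r\sigma_r'\delta^2W_{ij}^2),\qquad y_i=a^2W_{ij}^2\int\frac{\psi^2\,dt}{1+\psi\,\alpha_{-j}(X_i)}\lesssim ha^2 .$$
The product over bin $r$ is $1+\sigma_r\sigma_r'x_r+O(x_r^2)$, where
$$x_r=\sum_{i\text{ in bin }r}(y_i+\delta^2W_{ij}^2)\lesssim\bar N\iota\le K^{-1/2}.$$
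Averaging over the independent signs gives $\mathcal I\lesssim\bar N\iota\,(1+C/K)^K\lesssim\bar N\iota$.

*Case (II).* The law of the $T_i$ does not depend on $\xi_j$. Given the $T_i$, the signs $\sigma_r$ are independent. Their posterior means depend on disjoint bins, so these means are independent too.

Let $\rho_r$ be the expected squared posterior mean of $\sigma_r$. If $p_r^\pm$ are the densities of the $T_i$ in bin $r$ given $\sigma_r=\pm1$, subadditivity of the squared Hellinger distance gives
$$\rho_r=\int\frac{(p_r^+-p_r^-)^2}{2(p_r^++p_r^-)}\le\int\Big(\sqrt{p_r^+}-\sqrt{p_r^-}\Big)^2\lesssim\bar Nha^2 .$$
Put $x_r=\delta^2\sum_{i\text{ in bin }r}W_{ij}^2\le\bar N\delta^2$. Integrating the Gaussian responses first, and then the $T_i$, gives
$$\mathcal I=(\sinh x_l+\rho_l\cosh x_l)\prod_{r\ne l}(\cosh x_r+\rho_r\sinh x_r).$$
Condition (II) says that $\bar N^2\delta^2\iota\le1/K$, so in particular $x_r\le1$. The first factor is $O(\bar N\iota)$, and each other factor is at most $1+C/K$. This proves (15).

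### Conclusion

Combining Step 1 with (13)–(15) gives
$$\mathrm{KL}\lesssim n\big(v^4+hb^4+s\delta^2\iota+\mathbf 1_{\rm(II)}hb^2ma^2+m\delta^2\pi^2\bar N\iota\big)+o(1)$$
$$\lesssim\frac{Q^2}{nh}+\frac Qs+\mathbf 1_{\rm(II)}Qma^2+\frac{QL^2n}{mK}+o(1).$$
The right side tends to zero, which proves Proposition 7. ∎

## 5. Proofs of the theorems

### Theorem 1(a)

Since $s\le s_*$, we have $V\le\max((nh_0)^{-1},k^{-\gamma-1/4})\le n^{-1/2}$.

We check that $sk_*\le n^{1-c_0}$ for a small $c_0$. If $k\ge n^{c_0}k_*$, this follows from $s\le d=n/k$. Otherwise, using $k_*\le n^{2/3}$,
$$sk_*=Vk^{2\gamma}k_*\le n^{1/2+2\gamma c_0}\sqrt{k_*}\le n^{5/6+2\gamma c_0}.$$
So Proposition 3 applies.

Put $a_{t,l}(x)=h^{-1}\mathcal K(\frac{x-t}h)(\frac{x-t}h)^l$. The value $\tilde f(t)$ is the first entry of $\hat H(t)^{-1}(\Gamma(a_{t,l}))_l$, where
$$\hat H(t)_{ll'}=\frac1n\sum_ia_{t,l+l'}(T_i),\qquad\Gamma(a)=\frac1n\sum_ia(T_i)(Y_i-g(X_i)).$$
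The observable matrix $\hat H(t)$ has a uniformly positive definite mean. Bernstein's inequality on a grid, as in Section 3.1, gives $\sup_t\|\hat H(t)^{-1}\|\lesssim1$ whp.

With bars now denoting averages over $I$,
$$\Gamma(a)=\sum_I\frac{|I|}n\Big[\operatorname{Cov}_I(a,Y-g)+\bar a\;\overline{f(T)+\varepsilon}\Big].$$
Whp $\bar a=O(1)$. The average $\overline{f(T)+\varepsilon}$ does not depend on $a$. By Chebyshev's inequality along progressions, it is $\tilde O(n^{-1/2})$ with probability tending to one.

Apply Proposition 3 to each $a_{t,l}$ with $t$ in a grid of mesh $n^{-2}$. Define $\hat f(t)$ by replacing $\Gamma(a_{t,l})$ with the weighted average of the two resulting statistics at the nearest grid point. Moving to the grid changes $\Gamma$ by $O_P(1/n)$, uniformly in $t$.

We have $V/h\lesssim n^{-1/6}$. By (1), with probability tending to one,
$$\sup_t|\hat f(t)-\tilde f(t)|\lesssim h_0^\beta\Big(L^{-2}+\tilde O\big(\sqrt{s/s_*}+\sqrt{h_0}+n^{-1/12}\big)\Big).$$
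This proves (a) for large $C$. ∎

### Theorem 1(b)

Put $\Lambda=(s/s_*)^{c_1}$ for a small constant $c_1$. Since $s_*\ge1/2$ and $s\le n^A$, we can make $\Lambda$ smaller than any prescribed positive power of $n$. Also $s\ge\Lambda^{1/c_1}/2$. Taking $C\ge3/c_1$ gives $\Lambda\ge L^3$. Choose
$$h=\Lambda^{1/(2\beta+1)}h_0,\qquad K=\lceil\Lambda^3k\rceil,\qquad a_0^2=\min\Big\{\frac1s,\ \max\Big(\frac kn,\frac{\sqrt k}{nh_0}\Big)\Big\},$$
$$a=\Lambda^{-2}a_0,\qquad\delta=ch^\beta/(sa),$$
where $c\le1$ is the constant of Proposition 7.

We have $K\le n$ because $k\le\max(n^{2/3},n/s)$. By (1),
$$sa_0k^{-\gamma}\asymp B(h_0)\ge h_0^\beta\Lambda^{1/(2c_1)} .$$
For small $c_1$ it follows that $\delta\le\Lambda^{-2}K^{-\gamma}$.

Next we show that $\delta^2\le ha^2$. If $a_0^2\ge\sqrt k/(nh_0)$, then $k\ge k_*$ gives
$$ha^2\ge\Lambda^{-4}\sqrt k/n\ge\Lambda^{-4}k^{-2\gamma}\ge\delta^2 .$$
Otherwise $a_0^2=1/s$, and $\delta/(a\sqrt h)=c\Lambda^4h^{\beta-1/2}\le1$. In both cases $\iota\le2ha^2$, and therefore $Q\le2nh^{2\beta+1}=2\Lambda$.

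If $a_0^2\le\sqrt k/(nh_0)$, take $m=d$. Then $sa^2\le\Lambda^{-4}$ and $n\iota\le2\Lambda^{-3}\sqrt k$, so (I) holds.

Otherwise $a_0^2\le\min(1/s,k/n)$. Take $m=\max(s,\lceil n/k\rceil)\le d$. Then $ma^2\le2\Lambda^{-4}$, and
$$n^2\delta^2\iota\le2\Lambda^{-7}k\cdot nh_0k^{-2\gamma}\le2\Lambda^{-7}k\cdot h_0\sqrt{k_*}\le2\Lambda^{-7}k .$$
The last inequality uses $\gamma\ge\beta/2$. So (II) holds.

In both cases $mK\ge\Lambda^3n$, and (12) follows. Proposition 7 gives an error of order at least $h^\beta\ge\Lambda^{1/3}h_0^\beta$. ∎

### Theorem 2

Here $k=k_*$ and $V=s\sqrt{k_*}/n$. Put $h=\bar h$. Then
$$V\le h^{\beta+1/2},\qquad(nh)^{-1/2}\le h^\beta,\qquad h\sqrt{k_*}\le1,\qquad nh^{4\beta+1}\le1 .$$

*Upper bound.* We have $sk_*=nV\sqrt{k_*}\le n\sqrt h$, so Proposition 3 applies. Moreover $B(h)\le V\sqrt{2/h}\lesssim h^\beta$ and $h^{-1}\sqrt{V/n}\le h^\beta$.

Use the construction from Theorem 1(a), with bandwidth $h$ and degree $\lceil\beta\rceil$. It gives $|\hat f(t_0)-\tilde f(t_0)|=\tilde O(h^\beta)$ with probability tending to one. The oracle's bias is $O(h^\beta)$ by Taylor's theorem. By Chebyshev's inequality along progressions, its stochastic error is $\tilde O((nh)^{-1/2})$ with probability tending to one.

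*Lower bound.* If $V<n^{-1/2}$, then $h=h_0$. Take a uniform design, $g=0$ and $f=\pm L^{-1}h^\beta\psi$. The Kullback–Leibler divergence between the two sample laws is $O(L^{-2})$, which gives the claim.

If $V\ge n^{-1/2}$, apply Proposition 7 with
$$m=d,\qquad K=\lceil k_*\rceil,\qquad\delta=L^{-2}k_*^{-\gamma},\qquad a=\delta/\sqrt h .$$
Then $sa\delta=L^{-4}h^\beta$, $sa^2\le L^{-4}$ and $n\iota=2L^{-4}\sqrt{k_*}$, so (I) holds. Also $Q=2L^{-8}nV^2$. The three terms of (12) are bounded by constant multiples of $L^{-16}nh^{4\beta+1}$, $\sqrt h$ and $n^2/(dK)$, and each tends to zero. ∎
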